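\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\R{{\mathbb R}}
\def\E{{\mathcal E}}
\def\K{{\mathcal K}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title[Uniform affine restriction theorems]{Uniform affine restriction theorems at the Stein--Tomas endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the endpoint Stein--Tomas estimate for affine surface area measure, with uniform constants, for surfaces of bounded multiplicity in $\R^3$ and for convex polynomial graphs in every dimension. For arbitrary polynomial graphs we prove a weaker uniform estimate at the Stein--Tomas exponent.
\end{abstract}

\maketitle

Fix $d\ge3$ and write $n=d-1$, $\kappa=(d-1)/(d+1)$. If $\lambda$ is surface measure on a compact hypersurface in $\R^d$ with nonzero Gaussian curvature, the theorem of Stein and Tomas states that
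\begin{equation}\label{ST}
\|\hat f\|_{L^q(\lambda)}\le C\|f\|_p,\qquad q=\kappa p',
\end{equation}
for $1\le p\le 2(d+1)/(d+3)$. The affine restriction problem asks for the same estimate when the curvature may vanish. Here the surface is parametrized by $\gamma(\xi)=(\xi,\phi(\xi))$, with $\xi$ in an open set $\Omega\subset\R^n$, and from now on $\lambda$ is its affine surface area measure,
\[
d\lambda=\omega(\xi)\,d\xi,\qquad \omega=|\det H_\phi|^{1/(d+1)}.
\]
Oberlin \cite{O1,O2} proved the weak type version of \eqref{ST} at $p=4/3$. His constant depends only on $d$ and on bounds for the generic multiplicities (the cardinalities of almost all fibers) of $\nabla\phi$ and of
\[
\Psi(\xi_1,\dots,\xi_d)=\big(\gamma(\xi_1)-\gamma(\xi_j)\big)_{j=2}^d .
\]
We improve on this in three ways.

\begin{theorem}\label{t1}
Suppose that $\phi\in C^2(\Omega)$ and that $\nabla\phi$ and $\Psi$ have generic multiplicity at most $l$. Then, for $q=4\kappa$,
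\[
\|\hat f\|_{L^{q,4/3}(\lambda)}\le C(d,l)\,\|f\|_{4/3}.
\]
In particular, \eqref{ST} holds for $1\le p\le4/3$.
\end{theorem}

\begin{theorem}\label{t2}
There is $p_0(d,N)>2(d+1)/(d+3)$ such that \eqref{ST} holds for $1\le p<p_0$ in each of the following cases.

{\rm(i)} $\phi$ is a convex polynomial on $\R^n$ of degree at most $N$. The constant depends only on $d$, $N$ and $p$.

{\rm(ii)} $\phi$ is smooth and convex on a convex set $\Omega$, and $\lambda$ is restricted to a compact set $X\subset\Omega$ on which $\sum_{j=2}^N|\partial_e^j\phi|>0$ for every unit vector $e$. The constant may also depend on $\phi$ and $X$.
\end{theorem}

\begin{theorem}\label{t3}
Let $\phi$ be any real polynomial on $\R^n$ of degree at most $N$, and let $p=2(d+1)/(d+3)$, $\alpha=\kappa/(d+1)$. Then for every parallelepiped $\Pi\subset\R^d$,
\[
\|\hat f\|_{L^p(\lambda|_\Pi)}\le C(d,N)\,|\Pi|^{\alpha}\,\|f\|_p .
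\]
\end{theorem}

\noindent{\bf Comments:}

\noindent(a) For $d=3$, Theorem \ref{t1} contains the endpoint $L^{4/3}\to L^2$ estimate missing from \cite{O1,O2}. It applies uniformly to polynomials of bounded degree, and to compact pieces of real analytic surfaces. That endpoint was known for special classes, among them homogeneous and mixed homogeneous polynomials \cite{CKZ,Pa}. Li \cite{Li} obtained it for all smooth surfaces in $\R^3$ with an $\epsilon$ loss, and left open whether the loss is needed for polynomial surfaces or for convex surfaces of finite type. Theorems \ref{t1} and \ref{t2} show that it is not. For general smooth $\phi$ the estimate is false \cite{CZ,Li}.

\noindent(b) The closest result to Theorem \ref{t2} is due to Lee and Oh \cite{LO}. For convex analytic $\phi$ of finite type they obtain the Stein--Tomas endpoint when $d=3,4$, and estimates up to the endpoint when $d=5$. They use a damped Fourier decay estimate which fails for $d\ge6$ \cite{CDMM}. For rotationally symmetric surfaces see \cite{Sto}.

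\noindent(c) We do not prove \eqref{ST} in the whole Stein--Tomas range for nonconvex polynomials when $d\ge4$. Theorem \ref{t3} reaches the right $p$, but with $q=p$ instead of $q=2$. The loss comes from the failure of $\ell^2$ decoupling on surfaces containing lines. By interpolation, Theorem \ref{t3} gives $L^p\to L^2(\lambda|_\Pi)$ bounds for $p\le2(d+3)/(d+7)$.

\noindent(d) Theorem \ref{t1} is a short deduction from an inequality in \cite{O2}. The use of decoupling for this problem comes from \cite{Li}; see also \cite{LY}. The rescaling of convex functions is that of \cite{BNW}. For nonvanishing curvature, Lemma \ref{weighted} is due to Carbery, Iliopoulou and Wang \cite{CIW}. The induction in Lemma \ref{bilinear} follows Wolff \cite{W}, the passage from bilinear to linear estimates follows Tao, Vargas and Vega \cite{TVV}, and the iteration in Lemma \ref{general} follows Pramanik and Seeger \cite{PS}.

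\medskip

We prove the dual estimates, for the operator
\[
\E g(z)=\int e^{iz\cdot\gamma(\xi)}g(\xi)\,d\lambda(\xi),\qquad z=(x,t)\in\R^n\times\R .
\]
Norms of $g$ are taken with respect to $\lambda$. Implicit constants may depend on $d$, $l$, $N$ and the exponents.

\begin{proof}[Proof of Theorem \ref{t1}]
For a Borel set $S$ of finite measure let $F_S$ be the convolution of $\chi_S\lambda$ with its reflection. Inequality (5) of \cite{O2} states that
\[
\|F_S\|_{d,\infty}\lesssim\lambda(S)^{(d-1)/d}.
\]
Since $\|F_S\|_1=\lambda(S)^2$, it follows that
\[
\|F_S\|_r\lesssim\lambda(S)^{2-1/(\kappa r')},\qquad 1<r<d .
\]
Suppose $|g|\le\chi_S$ and $|g'|\le\chi_{S'}$. The Fourier transforms of $|\E g|^2$ and $|\E g'|^2$ are dominated by constant multiples of $F_S$ and $F_{S'}$. We apply Parseval's identity and then H\"older's inequality with unequal exponents:
\begin{equation}\label{off}
\int|\E g|^2|\E g'|^2\lesssim\|F_S\|_{5/3}\|F_{S'}\|_{5/2}
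\lesssim\lambda(S)^{\frac2{q'}+\frac1{10\kappa}}\,\lambda(S')^{\frac2{q'}-\frac1{10\kappa}} .
\end{equation}
Both exponents on the right are positive.

Now let $g$ be bounded with support of finite measure, and let $g^*$ be its decreasing rearrangement. The set $S_k=\{g^*(2^{k+1})<|g|\le g^*(2^k)\}$ has measure at most $2^{k+1}$. Put $u_k=\E(g\chi_{S_k})$ and $a_k=2^{k/q'}g^*(2^k)$. By \eqref{off}, $\|u_ju_k\|_2\lesssim2^{-c|j-k|}a_ja_k$ for some $c>0$. Therefore
\begin{align*}
\|\E g\|_4^4&\lesssim\sum_{k_1\le k_2\le k_3\le k_4}\|u_{k_1}u_{k_4}\|_2\|u_{k_2}u_{k_3}\|_2\\
&\lesssim\sum_{k_1\le k_2\le k_3\le k_4}2^{-c(k_4-k_1)}\sum_{i=1}^4a_{k_i}^4
\lesssim\sum_ka_k^4\approx\|g\|_{q',4}^4 .
\end{align*}
Duality gives the first assertion. The second follows by interpolation with $p=1$, because $q>4/3$.
\end{proof}

The remaining proofs share three tools. Put $P=2/\kappa$ and $\rho=(d+1)/2$, so that $1/\rho+2/P=1$.

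The first is affine invariance. On any hypersurface, $\lambda$ is surface measure weighted by the power $1/(d+1)$ of the absolute Gaussian curvature. An affine map of $\R^d$ with Jacobian $V$ multiplies $\lambda$ by $V^\kappa$. It therefore multiplies
\begin{equation}\label{scale}
\|g\|_s,\quad\|\E g\|_r,\quad\|\E g\,\E g'\|_r\qquad\text{by}\qquad V^{\kappa/s},\quad V^{\kappa-1/r},\quad V^{2\kappa-1/r}.
\end{equation}

The second is the decoupling theory of Bourgain and Demeter \cite{BD1,BD2}. Let $1\le k\le n$, so that $P\le2(k+2)/k$. Fix a compact smooth graph in $\R^{k+1}$ with nonzero Gaussian curvature. Let $\tau$ range over a grid of cubes in $\R^k$ of side $\delta^{1/2}$, and suppose that $F_\tau$ has spectrum within $O(\delta)$ of the graph over $\tau$. Then
\begin{equation}\label{lp}
\Big\|\sum F_\tau\Big\|_P\le C_\epsilon\,\delta^{-\frac{k}{2(d+1)}-\epsilon}\Big(\sum\|F_\tau\|_P^P\Big)^{1/P}.
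\end{equation}
If the second fundamental form is definite, then
\begin{equation}\label{l2}
\Big\|\sum F_\tau\Big\|_P\le C_\epsilon\,\delta^{-\epsilon}\Big(\sum\|F_\tau\|_P^2\Big)^{1/2}.
\end{equation}
By Fubini's theorem and Minkowski's inequality, both estimates hold for functions on $\R^d$ whose spectra are mapped into these sets by an affine surjection $\R^d\to\R^{k+1}$.

The third is a covering remark. We will apply it to semialgebraic sets, for whose basic properties see \cite{BCR}.

\begin{lemma}\label{cover}
Let $Z_m\supset\dots\supset Z_0\supset Z_{-1}=\emptyset$ be compact subsets of a Euclidean space, and let certain open sets be assigned nonnegative costs. Suppose that each point of $Z_k\setminus Z_{k-1}$ has a neighborhood $U$ in $Z_k$ which is contained in open sets of arbitrarily small cost. Then $Z_m$ has a finite cover of arbitrarily small total cost.
\end{lemma}

\begin{proof}
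Once $Z_{k-1}$ is covered, the uncovered part of $Z_k$ is compact. Cover it by finitely many sets $U$, and then choose the open sets containing them.
\end{proof}

We turn to Theorem \ref{t2}. Let $B_r$ be the closed ball of radius $r$ about $0$ in $\R^n$. Let $\K$ be the compact family of convex polynomials $\psi$ of degree at most $N$ such that $\psi(0)=0$, $\nabla\psi(0)=0$, and
\begin{equation}\label{norm}
\psi\le1\ \text{ on }B_1,\qquad \max\{\psi(y),\psi(-y)\}\ge1\ \text{ for }|y|=\sqrt n .
\end{equation}
A convex polynomial which is affine on a segment is affine on the whole line. By convexity it grows at most linearly on every parallel line, so it is affine there too. Thus members of $\K$ are strictly convex, and so is every convex polynomial $\phi$ with $\det H_\phi\not\equiv0$.

For such a $\phi$ put $\phi_\xi(y)=\phi(\xi+y)-\phi(\xi)-\nabla\phi(\xi)\cdot y$. We call a linear map $A$ {\it adapted} to $(\xi,h)$ if $h^{-1}\phi_\xi\circ A$ satisfies \eqref{norm}, and so belongs to $\K$. Adapted maps exist, by John's theorem applied to the symmetric convex body $\{y:\phi_\xi(\pm y)\le h\}$. If $\phi\in\K$, $\xi\in B_1$ and $h\le1$, then \eqref{norm} and the bound $\phi_\xi(y)\lesssim|y|^2$ on $B_1$ give
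\begin{equation}\label{inv}
\|A^{-1}\|\lesssim h^{-1/2}.
\end{equation}

\begin{lemma}\label{step}
Given $\epsilon,c>0$ there is $\delta\in(0,1/2)$ with the following property. For every $\psi\in\K$ there are a finite Borel partition of $B_1$ into sets $\tau$ and numbers $h_\tau\in[\delta,1/2]$ such that:

{\rm(a)} $\tau\subset\xi+AB_1$ whenever $\xi\in\tau$ and $A$ is adapted to $(\xi,h_\tau)$;

{\rm(b)} if each $F_\tau$ has spectrum within $\delta$ of the graph of $\psi$ over $\tau$, then
\[
\Big\|\sum F_\tau\Big\|_P^2\le c\sum h_\tau^{-\epsilon}\|F_\tau\|_P^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{inv}, (a) holds if $h_\tau\ge C(\operatorname{diam}\tau)^2$. If (b) holds for $\psi$ and $\delta$, it holds with $\delta/2$ for all functions within $\delta/2$ of $\psi$ on $B_1$. By compactness we may therefore fix $\psi$. Let $\gamma$ parametrize its graph.

Let $M\subset\R^n$ be a smooth semialgebraic manifold of dimension $k\ge1$. Call $\xi\in M$ {\it elliptic} if there is an affine function $\ell$ on $\R^d$ such that $\ell\circ\gamma|_M$ has a critical point at $\xi$ with positive definite Hessian. The elliptic points form a semialgebraic set, and we claim that it is dense in $M$.

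Given $\xi_0\in M$, choose $k$ of the coordinates, denoted $y$, forming a chart on $M$ near $\xi_0$. The function $\psi_{\xi_0}(\xi-\xi_0)$ is affine in $\gamma(\xi)$ and has a strict minimum at $\xi_0$. For small $a\in\R^k$, the function $\psi_{\xi_0}(\xi-\xi_0)-a\cdot y$ thus has a local minimum on $M$ near $\xi_0$. By Sard's theorem this minimum is nondegenerate for almost every $a$. This proves the claim.

The nonelliptic points of $M$ consequently have dimension less than $k$. By downward induction we obtain closed semialgebraic sets $\R^n=Z_n\supset\dots\supset Z_{-1}=\emptyset$ such that $Z_k\setminus Z_{k-1}$ is a smooth $k$-manifold, all of whose points are elliptic if $k\ge1$.

Let $U$ be a small neighborhood in $Z_k$ of one of these points. The map $(y,\ell)$ carries $\gamma(U)$ into a graph in $\R^{k+1}$ with definite second fundamental form. Cut the $\delta_U$-neighborhood of $U$ into pieces $\tau$ according to the cube of side $\delta_U^{1/2}$ containing $y$. The pieces have diameter $O_U(\delta_U^{1/2})$, so we may take $h_\tau=C_U\delta_U$. When $k=0$ we use a single piece. For $\delta\le\delta_U$, \eqref{l2} gives
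\[
\Big\|\sum F_\tau\Big\|_P\le C_U'\,\delta_U^{\epsilon/4}\Big(\sum h_\tau^{-\epsilon}\|F_\tau\|_P^2\Big)^{1/2},
\]
where the sums are over these pieces. Take $C_U'\delta_U^{\epsilon/4}$ as the cost of the neighborhood. By Lemma \ref{cover} we can cover $B_1$ at total cost at most $\sqrt c$. Make the pieces disjoint and apply the triangle inequality.
\end{proof}

In the next two lemmas $\E$ is the operator associated with some $\psi\in\K$. An {\it $R$-tube with direction $\xi$} is a translate of
\[
\{(x,t):|t|\le R,\ |x+t\nabla\psi(\xi)|\le R^{1/2}\}.
\]

\begin{lemma}\label{weighted}
Suppose that $g$ vanishes outside $\Sigma\subset B_1$ and that $E$ lies in a ball of radius $R\ge1$. Then
\[
\int_E|\E g|^2\le C_\epsilon R^\epsilon\sup_T|E\cap T|^{1/\rho}\,\|g\|_2^2,
\]
where $T$ ranges over the $R$-tubes with direction in $\Sigma$.
\end{lemma}

\begin{proof}
After modulating $g$ we may center the ball at the origin. Choose a Schwartz function $\beta$ with spectrum in $[-1,1]$ and with $|\beta|\ge1$ on $[-1,1]$. Put $u=\beta(t/R)\E g$. For $G\ge0$ let $[G]_\Sigma=\sup_T\|G\|_{L^\rho(T)}$.

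We prove the following by induction on the dyadic size of $h\in[1/R,1]$. If $\xi\in B_1$, $A$ is adapted to $(\xi,h)$, and $\Sigma\subset B_1\cap(\xi+AB_1)$, then
\begin{equation}\label{ind}
\int|u|^2G\le C_1(Rh)^\epsilon\,[G]_\Sigma\,\|g\|_2^2 .
\end{equation}
The lemma is the case $\xi=0$, $h=1$, $A=I$, $G=\chi_E$. Let $\delta$ be given by Lemma \ref{step}, for a constant $c$ chosen below.

An affine change of frequency variables replaces $\psi$ by $h^{-1}\psi_\xi\circ A\in\K$. In these {\it normalized} variables the spectrum of $u$ is within $1/(Rh)$ of the new graph over $B_1$. The unit cylinder in the normalized physical variables is
\[
Q_0=\{|t|\le1/h,\ |A^{\mathsf T}(x+t\nabla\psi(\xi))|\le1\},\qquad|Q_0|\approx(h|\det A|)^{-1}.
\]
For $\xi'\in\Sigma$ we have $|A^{\mathsf T}(\nabla\psi(\xi')-\nabla\psi(\xi))|\lesssim h$. By \eqref{inv}, it follows that $|x+t\nabla\psi(\xi')|\lesssim h^{-1/2}$ on $Q_0$. Hence
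\begin{equation}\label{fit}
\text{$(Rh)^{1/2}Q_0$ fits in a bounded dilate of any $R$-tube with direction in $\Sigma$.}
\end{equation}

Suppose first that $Rh\le\delta^{-2}$. The normalized spectrum of $u$ is bounded, so $|u|^2\lesssim|u|^2*w$, where $w$ is an even, rapidly decreasing weight of integral one adapted to $Q_0$. By \eqref{fit} and H\"older's inequality, $w*G\lesssim|Q_0|^{-1/\rho}[G]_\Sigma$. On $\Sigma$ we have
\[
\omega\lesssim\big(h^n|\det A|^{-2}\big)^{1/(d+1)}\approx h|Q_0|^{1/\rho},
\]
so Plancherel's theorem in $x$ gives $\|u\|_2^2\lesssim Rh|Q_0|^{1/\rho}\|g\|_2^2$. Thus \eqref{ind} holds with $C_1=C\delta^{-2}$.

Now suppose that $Rh>\delta^{-2}$. Apply Lemma \ref{step} to the normalized function. This partitions $\Sigma$ into sets $\tau$, and we write $g=\sum g_\tau$ and $u=\sum u_\tau$ accordingly. In the normalized variables, tile space by cubes $Q$ of side $1/\delta$. Let $\beta_Q$ be rescaled translates of a fixed Schwartz function, with $|\beta_Q|\ge1$ on $Q$ and spectrum in the ball of radius $\delta/2$ about $0$. H\"older's inequality and Lemma \ref{step} give
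\[
\int|u|^2G\le\sum_Q\|G\|_{L^\rho(Q)}\|\beta_Qu\|_P^2
\le c\sum_\tau h_\tau^{-\epsilon}\sum_Q\|G\|_{L^\rho(Q)}\|\beta_Qu_\tau\|_P^2 .
\]
Choose $H_{Q,\tau}\ge0$ with $\|H_{Q,\tau}\|_\rho=1$ and $\|\beta_Qu_\tau\|_P^2=\int|\beta_Qu_\tau|^2H_{Q,\tau}$. The inner sum is then $\int|u_\tau|^2G_\tau$, where
\[
G_\tau=\sum_Q\|G\|_{L^\rho(Q)}|\beta_Q|^2H_{Q,\tau}.
\]
Since $\sum_Q|\beta_Q|^2\lesssim1$, Jensen's inequality shows that, for every tube $T$ with direction in $\Sigma$,
\[
\int_TG_\tau^\rho\lesssim\sum_Q\|G\|_{L^\rho(Q)}^\rho\sup_T|\beta_Q|^2\lesssim[G]_\Sigma^\rho .
\]
For the last step, \eqref{fit} shows that the cubes meeting $2^jT$ lie in $O(2^{dj})$ translates of $T$, while the other cubes satisfy $\sup_T|\beta_Q|^2\lesssim2^{-2dj}$. So $[G_\tau]_\tau\le C_0[G]_\Sigma$ with $C_0$ independent of $\delta$. We take $c=1/C_0$.

By Lemma \ref{step}(a), each nonempty $\tau$ satisfies the hypothesis of \eqref{ind} with $hh_\tau\in[1/R,h/2]$ in place of $h$. The induction hypothesis therefore gives
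\[
\int|u|^2G\le cC_0C_1\sum_\tau h_\tau^{-\epsilon}(Rhh_\tau)^\epsilon[G]_\Sigma\|g_\tau\|_2^2=C_1(Rh)^\epsilon[G]_\Sigma\|g\|_2^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{bilinear}
There is $r_0(d,N)<P/2$ with the following property. Suppose that $g,g'$ vanish outside $\Sigma,\Sigma'\subset B_{1/2}$ respectively, and that $\nabla\psi(\Sigma)$ and $\nabla\psi(\Sigma')$ are separated by a distance $\gtrsim1$. Then
\[
\|\E g\,\E g'\|_r\lesssim\|g\|_2\|g'\|_2,\qquad r>r_0 .
\]
\end{lemma}

\begin{proof}
Let $\|g\|_2=\|g'\|_2=1$, $u=\E g$ and $u'=\E g'$. These functions are bounded. So it is enough to find $s_0(d,N)>0$ such that
\begin{equation}\label{gain}
\int_E|uu'|\lesssim V^{1/\rho-s_0}\qquad\text{whenever $V\ge1$ and $|E|\le V$.}
\end{equation}
Indeed, the rearrangement of $uu'$ at $V$ is then $O(V^{-2/P-s_0})$.

Fix a smooth $\chi\ge0$, supported in $B_1$ and equal to $1$ on $B_{1/2}$. For unit $z$, at each point of $B_1$ some derivative of $z\cdot\gamma$ of order between $1$ and $N$ is bounded below, uniformly over $\K$. Van der Corput's estimate \cite[Ch.~VIII, \S2]{St} therefore gives decay of order $1/N$ for $C^1$ amplitudes. Since $\chi\omega$ is uniformly H\"older continuous, mollification yields
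\begin{equation}\label{decay}
|\E\chi(z)|\lesssim|z|^{-1/a}
\end{equation}
for some $a=a(d,N)\ge1$. Put $R_0=V^a$.

Let $m(R)$ be the supremum of $\int_E|uu'|$ over sets $E$ with $|E|\le V$ lying in a ball of radius $R$. We claim that, for $1\le R\le R_0$ and $0<\mu\le1$,
\begin{equation}\label{rec}
m(R)\lesssim R_0^\epsilon\,\mu^{1/(2\rho)}V^{1/\rho}+\mu^{-2}m(R^{1/2}).
\end{equation}
Remove from $E$, one at a time, $R$-tubes with direction in $\Sigma$ which contain a part of measure more than $\mu V$ of what remains. At most $1/\mu$ tubes are removed. By Lemma \ref{weighted} and the Cauchy--Schwarz inequality, the integral over the remainder is bounded by the first term of \eqref{rec}. Do the same for $\Sigma'$, starting again from $E$. Points belonging to neither remainder lie in at most $\mu^{-2}$ intersections of two transverse tubes, each of diameter $O(R^{1/2})$. This proves \eqref{rec}.

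Trivially $m(R)\lesssim R^d$, so $m(R)\lesssim V^{1/(2\rho)}$ for $R\le V^{1/(2d\rho)}$. If $m(R^{1/2})\lesssim V^{1/\rho-s}$, then \eqref{rec} with $\mu=V^{-s/3}$ and small $\epsilon$ gives $m(R)\lesssim V^{1/\rho-s/(7\rho)}$. After a number of steps depending only on $d$ and $N$, we obtain $m(R_0)\lesssim V^{1/\rho-s}$ with $s=s(d,N)>0$.

For general $E$, tile $\R^d$ by cubes $Q$ of side $R_0$ and put $\mu=V^{-s/2}$. The cubes with $|E\cap Q|>\mu V$ contribute $O(V^{1/\rho-s/2})$ to \eqref{gain}. Divide the other cubes into $2^d$ classes, each consisting of $R_0$-separated cubes, and let $E_0$ be the part of $E$ in one class. Suppose that $F$ is supported in $E_0$ and $\|F\|_2=1$. Expand the square below into pairs of cubes. The dual of Lemma \ref{weighted} on the diagonal, and \eqref{decay} off it, give
\[
\int|\hat F\circ\gamma|^2\chi\,d\lambda\lesssim R_0^\epsilon(\mu V)^{1/\rho}+R_0^{-1/a}\|F\|_1^2\le R_0^\epsilon(\mu V)^{1/\rho}+1 .
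\]
By duality the same bound holds for $\int_{E_0}|u|^2$ and $\int_{E_0}|u'|^2$. For small $\epsilon$, depending only on $d$ and $N$, this proves \eqref{gain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
(i) We may assume that $\det H_\phi\not\equiv0$. Put
\[
b(\xi,\xi')=(\nabla\phi(\xi)-\nabla\phi(\xi'))\cdot(\xi-\xi').
\]
In coordinates adapted to $(\xi,h)$, the function $b/h$ is the corresponding function for some $\psi\in\K$. The latter is uniformly bounded on bounded sets. It also satisfies $b(0,y)\ge\psi(y)$, and $\psi(y)\gtrsim|y|$ for $|y|\ge1/2$. It follows that $b$ is a quasi-metric, that its ball of radius $h$ about $\xi$ lies between two fixed dilates of $\xi+AB_1$, and that Lebesgue measure is doubling. All constants are uniform.

By \cite{HK} there are $\eta\in(0,1)$ and nested Borel partitions $\mathcal D_k$, $k\in\mathbb Z$, whose members contain a $b$-ball of radius $c\eta^k$ and have $b$-diameter at most $C\eta^k$. Write $\tau\sim\tau'$ if $\tau,\tau'\in\mathcal D_k$ have $b$-distance greater than $\eta^k$ while their parents have $b$-distance at most $\eta^{k-1}$. The products $\tau\times\tau'$ partition the complement of the diagonal. So, with $g_\tau=g\chi_\tau$ and $u_\tau=\E g_\tau$,
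\[
(\E g)^2=\sum_{\tau\sim\tau'}u_\tau u_{\tau'} .
\]

For each such pair choose $\xi\in\tau$, $h=C\eta^k$ and $A$ adapted to $(\xi,h)$, with $C$ so large that $\tau\cup\tau'\subset\xi+AB_{1/2}$. Put $V=h|\det A|$. In the adapted coordinates $b\gtrsim1$ on $\tau\times\tau'$, so the gradients are separated. Fix $r$ with
\[
\max\{r_0,\,d/(d-1)\}<r<P/2,
\]
and note that $r<2$. Lemma \ref{bilinear} and \eqref{scale} give
\begin{equation}\label{pair}
\|u_\tau u_{\tau'}\|_r\lesssim V^{\kappa-1/r}\|g_\tau\|_2\|g_{\tau'}\|_2,\qquad\lambda(\tau\cup\tau')\lesssim V^\kappa .
\end{equation}

Consider the pairs for which $V$ lies in one dyadic interval. Their ellipsoids $\xi+AB_1$ have bounded overlap. To see this, suppose that two of them meet and that $h\le h'$. The first then lies in a fixed dilate of the second, so $|\det A|\lesssim|\det A'|$, and hence $h'\lesssim h$. The doubling property now bounds the overlap.

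The spectrum of $u_\tau u_{\tau'}$ lies in $(2\xi+AB_1)\times\R$, and the sets $2\xi+AB_2$ have bounded overlap. Inserting smooth cutoffs and interpolating between $L^1$ and $L^2$, we see that these pairs satisfy
\[
\Big\|\sum u_\tau u_{\tau'}\Big\|_r^r\lesssim\sum\|u_\tau u_{\tau'}\|_r^r .
\]

Now let $|g|\le\chi_S$ with $\lambda(S)=M$. For the pairs just considered, the numbers $\|g_\tau\|_2\|g_{\tau'}\|_2$ are $O(\min\{M,V^\kappa\})$ and have sum $O(M)$. By \eqref{pair},
\[
\|\E g\|_{2r}^2\lesssim\sum_{V\text{ dyadic}}V^{\kappa-1/r}M^{1/r}\min\{M,V^\kappa\}^{1-1/r}\lesssim M^{2-1/(\kappa r)} .
\]
The series converges at infinity because $r<P/2$, and at zero because $r>d/(d-1)$. Thus $\E$ is of restricted type $(q',p')$ for $p'=2r$ and $q=\kappa p'$. We have $q'\le p'$ whenever $p'\ge2d/(d-1)$. Marcinkiewicz interpolation with the $L^1\to L^\infty$ bound therefore proves (i), with $p_0'=2\max\{r_0,d/(d-1)\}<P$.

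(ii) Let $\xi$ be near $X$. If $\phi_\xi(\pm se)\le h$ with $|e|=1$ and $s>0$ small, then Taylor's formula and the finite type hypothesis give $s^N\lesssim h+s^{N+1}$. So for small $h$ adapted maps exist and satisfy $\|A\|\lesssim h^{1/N}$. The function $h^{-1}\phi_\xi\circ A$ then differs from its Taylor polynomial of degree $N$ by $O(h^{1/N})$ in every space $C^k(B_L)$. Any limit of these functions as $h\to0$ belongs to $\K$. Their distance from $\K$ in $C^k(B_L)$ thus tends to zero with $h$, uniformly in $\xi$.

The proof of (i) used Lemma \ref{step} for only one value of $\epsilon$, and we noted that its conclusion is stable under small perturbations of $\psi$. Otherwise it used only convexity and bounds on finitely many derivatives over a fixed ball, which persist near $\K$. Hence Lemmas \ref{weighted} and \ref{bilinear}, for that $\epsilon$, hold for all rescalings with $h\le h_0$; a rescaling of a rescaling is again one, with smaller $h$. If $g$ is supported in a sufficiently small ball and the partitions $\mathcal D_k$ are constructed in that ball, only pairs with $h\le h_0$ occur, and the proof of (i) applies. Finitely many such balls cover $X$.
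\end{proof}

It remains to prove Theorem \ref{t3}. Let $\mathcal G$ be the family of affine images of graphs of polynomials of degree between $2$ and $N$. We now regard $g$ as a function on the surface.

\begin{lemma}\label{general}
There is $C(d,N)$ with the following property. For every $\Gamma\in\mathcal G$, the set $\Gamma\cap[0,1]^d$ has a finite Borel partition into a set $\Gamma_0$ and sets $\tau$, each $\tau$ lying in a parallelepiped of volume $V_\tau$, such that
\[
\|\E g\|_P\le C\|g\|_P+\frac12\Big(\sum_\tau V_\tau^{-\alpha P}\|\E(g\chi_\tau)\|_P^P\Big)^{1/P}
\]
for all $g$ supported in $\Gamma\cap[0,1]^d$.
\end{lemma}

\begin{proof}
It suffices to show that every sequence $\Gamma_j$ in $\mathcal G$ has a subsequence along which the conclusion holds with one constant. Write $\Gamma_j=\{W_j=0\}$, where $W_j$ is an irreducible polynomial of degree at most $N$ with norm one. We may assume that $W_j\to W\ne0$. Put $Z=\{W=0\}\subset\R^d$. Any neighborhood of $Z\cap[0,1]^d$ contains $\Gamma_j\cap[0,1]^d$ for large $j$.

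Choose coordinates $(\xi,w)\in\R^n\times\R$ in which $W$ and every $W_j$ has constant leading coefficient as a polynomial in $w$. The discriminants of the $W_j$ in $w$ are nonzero polynomials in $\xi$ of bounded degree. After normalizing them we may assume that they converge to a polynomial $\Delta\ne0$.

There are closed semialgebraic sets $Z=Z_n\supset\dots\supset Z_{-1}=\emptyset$ with these properties:
\begin{itemize}
\item $Z_k\setminus Z_{k-1}$ is a smooth $k$-manifold, locally contained in a smooth hypersurface whose second fundamental form has constant rank $r\le k$;
\item $Z_n\setminus Z_{n-1}$ is locally a smooth graph over $\xi$, and $\Delta\neq0$ on it.
\end{itemize}
Indeed, near a generic point a $k$-dimensional semialgebraic set is a graph over $k$ coordinates. Keeping just one of the other coordinates as a function of these gives a cylinder of locally constant rank $r\le k$. The exceptional points have lower dimension and are placed in $Z_{k-1}$. We apply Lemma \ref{cover} to the sets $Z_k\cap[0,1]^d$, distinguishing two cases.

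{\it Case $r=n$.} Let $(\xi_0,w_0)$ be the point in question. Choose a small complex disc $D'$ about $w_0$, and then a small complex ball $D$ about $\xi_0$, so that $\Delta\ne0$ on $\overline D$ and $W\ne0$ on $\overline D\times\partial D'$. We may arrange that the points of $Z$ in $\overline D\times\overline{D'}$ form the graph of a function $\varphi$ with $\det H_\varphi\ne0$.

For large $j$, the roots of $W_j(\xi,\cdot)$ in $D'$ are simple. They are therefore given by at most $N$ uniformly bounded holomorphic functions on $D$. A root which is real at one real point is real at all of them. By Montel's theorem the real roots converge to $\varphi$, with all derivatives, on a smaller ball. The Stein--Tomas theorem now gives $\|\E g\|_P\le C\|g\|_2\le C'\|g\|_P$, uniformly for large $j$, when $g$ is supported in a fixed neighborhood of $(\xi_0,w_0)$. We assign this neighborhood cost zero.

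{\it Case $r<n$.} In suitable affine coordinates centered at the point, the hypersurface of rank $r$ is $w=\varphi(v,y)$, where $v\in\R^r$, $y\in\R^{n-r}$ and $\varphi_{vv}$ is invertible. Since $H_\varphi$ has constant rank, the level sets of $\nabla\varphi$ are locally affine \cite{HN}. They have the form $v=Y_s(y)$, where $Y_s$ is affine, depends smoothly on $s\in\R^r$, and satisfies $Y_s(0)=s$. Let $\ell_s$ be the affine function tangent to $\varphi$ along this level set.

Fix a small $\eta>0$. For $|s|\lesssim\eta$ and $\sigma\le\eta$, consider the plank
\[
L(s,\sigma)=\{|v-Y_s(y)|\le\sigma,\ |y|\le\eta\}.
\]
On it,
\[
\varphi-\ell_s=\tfrac12\big\langle\varphi_{vv}(s,0)(v-Y_s(y)),\,v-Y_s(y)\big\rangle+O(\eta\sigma^2).
\]
Use the affine functions $(v-Y_s(y))/\sigma$ and $(w-\ell_s)/\sigma^2$ as coordinates on $\R^{r+1}$. They map the $O(\eta\sigma^2)$-neighborhood of the graph over $L(s,\sigma)$ to within $O(\eta)$ of a nondegenerate quadric. By \eqref{lp}, this neighborhood decouples in $\ell^P$, with constant $C_\epsilon\eta^{-r/(2(d+1))-\epsilon}$, into pieces on which $v-Y_s(y)$ lies in a cube of side $\eta^{1/2}\sigma$. Since
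\[
Y_{s'}(y)-Y_s(y)=s'-s+O(\eta|s'-s|),
\]
each piece lies over a plank $L(s',C_2\eta^{1/2}\sigma)$ with $|s'-s|\lesssim\sigma$. (When $r=0$ there is one piece, and no decoupling is needed.)

Start from $L(0,\eta)$ and repeat this $J$ times, reaching planks of width $\sigma_J=\eta(C_2\eta^{1/2})^J$. We have partitioned a thin neighborhood of the graph over $L(0,\eta)$ into pieces lying in parallelepipeds of a common volume $V_\tau\lesssim\sigma_J^{r+2}$. Let the cost of this neighborhood be the product of the decoupling constant and $V_\tau^\alpha$. It is at most a constant times
\[
\Big(C_\epsilon\,\eta^{-\frac r{2(d+1)}-\epsilon}\,(C_2\eta^{1/2})^{\alpha(r+2)}\Big)^J .
\]
The inequality $r<n$ is equivalent to $\alpha(r+2)>r/(d+1)$. So if $\epsilon$ and then $\eta$ are small enough, the cost tends to zero as $J\to\infty$.

Lemma \ref{cover} now gives a finite cover of $Z\cap[0,1]^d$ with total cost at most $1/2$. For large $j$ it covers $\Gamma_j\cap[0,1]^d$. Let $\Gamma_0$ be the part lying in neighborhoods from the first case, make the remaining pieces disjoint, and apply the triangle inequality.
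\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Fix a compact subset $X$ of the graph of $\phi$ on which the curvature does not vanish. Let $\mathcal A$ be the least constant such that
\[
\|\E g\|_P\le\mathcal A\,|\Pi|^\alpha\|g\|_P
\]
for all parallelepipeds $\Pi$ and all $g$ supported in $X\cap\Pi$.

We first check that $\mathcal A$ is finite. By B\'ezout's theorem, members of $\mathcal G$ have bounded area and bounded total absolute curvature in the unit cube. H\"older's inequality and affine invariance then give $\lambda(\Pi)\lesssim|\Pi|^\kappa$. Hence the Stein--Tomas theorem on $X$ yields
\[
\|\E g\|_P\le C_X\|g\|_2\lesssim C_X|\Pi|^{\alpha}\|g\|_P .
\]

By \eqref{scale}, the inequality defining $\mathcal A$ is affine invariant. Map $\Pi$ to the unit cube, apply Lemma \ref{general}, and estimate each term $\E(g\chi_\tau)$ using $\mathcal A$. This gives $\mathcal A\le C+\mathcal A/2$, so $\mathcal A\le2C$ independently of $X$. Let $X$ exhaust the set where the curvature is nonzero. Since $P=p'$, the theorem follows by duality.
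\end{proof}

\end{document}
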